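\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Fle}{\mathcal{F}_{\le}}
\newcommand{\Fsq}{\mathcal{F}_{\le^2}}
\newcommand{\Ale}{\mathcal{A}_{\le}}
\newcommand{\Ble}{\mathcal{B}_{\le}}
\newcommand{\Cle}{\mathcal{C}_{\le}}
\newcommand{\eps}{\varepsilon}

\title{Approximability of the Eight-vertex Model in the Disordered Phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The partition function of the zero-field eight-vertex model on 4-regular graphs is NP-hard to approximate in the ordered phases, where one of the weights $a,b,c,d$ exceeds the sum of the other three. Cai, Liu, Lu and Yu gave an FPRAS in part of the disordered phase under two hypotheses on the weights, one linear and one quadratic. We remove the quadratic hypothesis, on general and on planar graphs. The new regions include parameters covered neither by the recent FPRAS for the six-vertex model nor by the known reduction to counting perfect matchings. We also give a randomized approximation scheme for the \emph{entire} disordered phase that runs in time $(n/\eps)^{O(\log n)}$. For positive weights, the phase transition is therefore the exact threshold of NP-hardness, unless NP has randomized quasi-polynomial algorithms.

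The proofs write the weights as squared moduli of Pfaffians. A norm inequality for multi-affine polynomials turns the signed identities among Pfaffians into closure properties and a conductance bound.
\end{abstract}

\section{Introduction}\label{sec:intro}

An orientation of a 4-regular graph $G$ is \emph{even} if every vertex has even in-degree. Number the half-edges at each vertex from 1 to 4, in cyclic order if $G$ is a plane graph. Record the local configuration by a string $x_1x_2x_3x_4$, where $x_i=1$ if the $i$th arrow leaves the vertex. Eight strings can occur. The zero-field \emph{eight-vertex model} gives them the nonnegative weights
\begin{equation}\label{eq:f}
f_{0011}=f_{1100}=a,\qquad f_{0110}=f_{1001}=b,\qquad f_{0101}=f_{1010}=c,\qquad f_{0000}=f_{1111}=d,
\end{equation}
and gives odd strings weight zero. The weight of an orientation is the product of its local weights. The \emph{partition function} $Z(G;a,b,c,d)$ is the total weight of all even orientations. When $d=0$ there are no sinks or sources, and one obtains the \emph{six-vertex model}.

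On the square lattice the model is ordered when one weight exceeds the sum of the other three, and \emph{disordered} when each weight is less than the sum of the other three~\cite{Bax}. On general graphs, exact evaluation is \#P-hard except for a few special nonnegative settings~\cite{CF}. The question for approximation is whether the complexity changes exactly at the phase transition.

We use the following sets of nonnegative quadruples $(a,b,c,d)$, mostly in the notation of~\cite{CLLY}.
\begin{itemize}[itemsep=0pt]
\item $\Fle$: each of $a,b,c,d$ is at most the sum of the other three. This is the closure of the disordered phase.
\item $\Fsq$: each of $a^2,b^2,c^2,d^2$ is at most the sum of the other three.
\item $\Ale=\{a+d\le b+c\}$, \ $\Ble=\{b+d\le a+c\}$, \ $\Cle=\{c+d\le a+b\}$.
\end{itemize}
Both $\Fsq$ and $\Ale\cap\Ble\cap\Cle$ are contained in $\Fle$.

Extending work on the six-vertex model~\cite{CLL}, Cai, Liu, Lu and Yu~\cite{CLLY} proved that for positive weights outside $\Fle$ approximation is NP-hard. They gave an FPRAS\footnote{A \emph{randomized approximation scheme} takes a graph with $n$ vertices and $\eps\in(0,1)$, and with probability at least $3/4$ outputs the partition function within relative error $\eps$. It is an FPRAS if its running time is polynomial in $n$ and $1/\eps$.} on $\Fsq\cap\Ale\cap\Ble\cap\Cle$, and on $\Fsq\cap\Ale\cap\Ble$ for planar graphs. Cai and Liu~\cite{CL2} carried these algorithms to further regions on planar and bipartite graphs by holographic transformations. In~\cite{CL1} they reduced all of $\Fsq$ to counting perfect matchings, and showed that no function outside $\Fsq$ is realized by a nonnegative matchgate. They also showed that positive weights outside $\Ale\cap\Ble\cap\Cle$ are at least as hard as counting perfect matchings.

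Two results of 2026 enlarged the tractable region. OpenAI~\cite{OAI} gave an FPRAS for perfect matchings in general graphs (see also~\cite{LM}), which with~\cite{CL1} covers $\Fsq$. Chen and Liu~\cite[Corollary~C.16]{ChL} gave an FPRAS on $\Fle\cap\{d=0\}$ through log-concave polynomials. None of these results treats $\Fle\setminus\Fsq$ on general graphs when $d>0$. That is the subject of this paper.

\begin{theorem}\label{thm:main}
Fix $(a,b,c,d)\in\Fle$.
\begin{enumerate}[(1),itemsep=0pt]
\item If $(a,b,c,d)\in\Ale\cap\Ble\cap\Cle$, there is an FPRAS for $Z(G;a,b,c,d)$ on all 4-regular graphs.
\item If $(a,b,c,d)\in\Ale\cap\Ble$, there is an FPRAS on 4-regular plane graphs.
\item If the four weights are positive, or if the four inequalities defining $\Fle$ are strict, there is a randomized approximation scheme on all 4-regular graphs with running time $(n/\eps)^{O(\log n)}$.
\end{enumerate}
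\end{theorem}

Part (3) and the hardness theorem of~\cite{CLLY} together locate the threshold.

\begin{corollary}
Assume $\mathrm{NP}\not\subseteq\mathrm{BPTIME}(n^{O(\log n)})$, and let $a,b,c,d>0$. Approximating $Z(G;a,b,c,d)$ is NP-hard if and only if $(a,b,c,d)\notin\Fle$.
\end{corollary}

\begin{remark}
Parts (1) and (2) are the algorithmic statements of~\cite{CLLY} with $\Fsq$ replaced by $\Fle$. For example, part (1) applies to $(5,5,8,1)$, and parts (2) and (3) apply to $(4,4,9,2)$. Neither point lies in $\Fsq$. The face $d=0$ of part (1) is the theorem of Chen and Liu, obtained here by a different method.
\end{remark}

\begin{remark}
We do not prove an FPRAS on all of $\Fle$, and that question remains open. The only points of $\Fle$ about which Theorem~\ref{thm:main} says nothing on general graphs are those where $d>0$, one of $a,b,c$ is zero, and one weight equals the sum of the others.
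\end{remark}

The hypothesis $\Fsq$ comes from the canonical path method~\cite{JS,McQ}, which exchanges trails between two configurations. Where the two configurations disagree on all four edges of a vertex, their joint weight is one of $a^2,b^2,c^2,d^2$, and the method needs these squares to satisfy the inequalities of $\Fle$. We take square roots instead. The region $\Fle$ is the set of side lengths of a possibly degenerate quadrilateral, and this allows us to write $f=|\psi|^2$ for a \emph{complex} Pfaffian $\psi$. The identities among Pfaffians then take the place of trail exchanges.

These identities have signs, so they do not directly say anything about weights. In Section~\ref{sec:properties} we attach a variable to every summed edge, which makes a partition function the squared norm of a multi-affine polynomial. We then show that any identity $PQ=\sum_kR_kS_k$ among such polynomials implies $\|P\|\|Q\|\le\sum_k\|R_k\|\|S_k\|$. Writing a count as the squared norm of a determinantal polynomial goes back to Godsil and Gutman~\cite{GG}. The proof of the inequality rotates one variable at a time, a device used by Walgate, Short, Hardy and Vedral~\cite{WSHV} to distinguish quantum states by local measurements. The inequality and its use for mixing are our main tool.

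In Section~\ref{sec:fpras} we deduce that a version of the directed-loop algorithm~\cite{RS,CLLY} mixes rapidly whenever configurations with two defects do not outweigh valid ones by more than a polynomial factor. The argument conditions on one edge at a time, in the spirit of Feder and Mihail~\cite{FM}. This gives parts (1) and (2).

Elsewhere in $\Fle$ the defects can dominate by an exponential factor. In Section~\ref{sec:quasi} we show that there is always a balanced cut on which they do not. We run the chain on the cut and evaluate the pieces recursively. The cut comes from the level sets of a two-defect partition function, much as in Seb\H{o}'s structure theorem for $T$-joins~\cite{Seb}. Its analysis adapts the hole relocation argument of~\cite{OAI}, and the level sets are learned by annealing, as in~\cite{JSV}.

\section{Preliminaries}\label{sec:prelim}

The parameters are fixed algebraic numbers, scaled so that $\max(a,b,c,d)=1$. We identify bit strings with sets, write $\oplus$ for symmetric difference, and omit the braces around singletons.

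\paragraph{Networks.}
Let $(V,E)$ be a graph, with loops and parallel edges allowed. Each edge $e$ consists of two half-edges $e',e''$, and $H$ is the set of all half-edges. A \emph{network} places at each vertex a nonnegative function of the bits on its half-edges. The weight $W(x)$ of $x\in\{0,1\}^H$ is the product of these functions. An edge $e$ is a \emph{defect} of $x$ if $x_{e'}\ne x_{e''}$. For $T\subseteq E$, let $Z(T)$ be the total weight of the assignments whose set of defects is $T$. The partition function is $Z(\emptyset)$.

Negating the variable $e'$ in its vertex function replaces $Z(T)$ by $Z(T\oplus e)$. The eight-vertex model is the network obtained by placing $f$ at each vertex and negating one half of every edge. In that network, a defect is an edge whose two arrows point in opposite directions.

Besides negating variables and \emph{pinning} them to constants, we use one more operation. Let $F$ be a function on $\{0,1\}^H$ and $J$ a set of disjoint pairs in $H$. For an assignment $\sigma$ to the unpaired variables and $y\in\{0,1\}^J$, let $\sigma y$ extend $\sigma$ by giving both members of each $g\in J$ the value $y_g$. \emph{Contracting} $J$ produces the function $\sigma\mapsto\sum_yF(\sigma y)$.

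\paragraph{Pfaffians.}
Let $A$ be a complex skew-symmetric matrix indexed by a linearly ordered set $H$, and let $A[x]$ be its principal submatrix on $x\subseteq H$. Put $\psi(x)=\Pf A[x]$, which is $1$ for empty $x$ and $0$ for odd $|x|$. Then $|\psi(x)|^2=|\det A[x]|$, and for all $\alpha,\beta\subseteq H$,
\begin{equation}\label{eq:wick}
\sum_{k\in\alpha\oplus\beta}(-1)^{|\{l\in\alpha\oplus\beta\,:\,l<k\}|}\;\psi(\alpha\oplus k)\,\psi(\beta\oplus k)=0 .
\end{equation}
These are the \emph{Wick relations}, also known as matchgate identities; see~\cite{DW} for a proof.

\paragraph{Conductance.}
Consider a reversible Markov chain that holds with probability at least $1/2$ and has stationary distribution $\pi>0$. Its \emph{conductance} $\Phi$ is the minimum, over proper nonempty sets $S$ of states, of the stationary flow out of $S$ divided by $\min\{\pi(S),1-\pi(S)\}$. After $t$ steps from a state $\sigma$, the total variation distance from $\pi$ is at most $\pi(\sigma)^{-1}\exp(-t\Phi^2/2)$~\cite{SJ}.

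\section{Closure Properties}\label{sec:properties}

For a complex polynomial $P$, let $\|P\|^2$ be the sum of the squared moduli of its coefficients. Call $F:\{0,1\}^H\to\mathbb{R}_{\ge0}$ a \emph{Wick function} if, for every linear order on $H$, there are multi-affine polynomials $\psi(x)$, $x\in\{0,1\}^H$, that satisfy~\eqref{eq:wick} and $\|\psi(x)\|^2=F(x)$.

\begin{theorem}\label{thm:closure}
Wick functions are closed under negation, pinning and contraction.
\end{theorem}

\begin{theorem}\label{thm:wick}
Let $(a,b,c,d)\in\Fle$ with $d>0$. Suppose every vertex function of a network is obtained from $f$ by negating and pinning variables. Then $W$ is a Wick function. Moreover, fix $T\subseteq E$ and edges $e_1,\dots,e_4$, not necessarily distinct, and put $z_I=Z(T\oplus\bigoplus_{i\in I}e_i)^{1/2}$. Then
\begin{equation}\label{eq:exchange}
z_{123}\,z_4\le z_{124}\,z_3+z_{134}\,z_2+z_{234}\,z_1 .
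\end{equation}
\end{theorem}

We begin with the norm inequality.

\begin{lemma}\label{lem:norm}
If $PQ=\sum_kR_kS_k$ and all of $P,Q,R_k,S_k$ are multi-affine, then
\[
\|P\|\|Q\|\le\sum_k\|R_k\|\|S_k\|.
\]
\end{lemma}

\begin{proof}
We use induction on the number of variables. With no variables this is the triangle inequality. Otherwise choose a variable $\xi$, and assume $P,Q\ne0$. For a multi-affine $X=X_0+\xi X_1$, put
\[
X^\varphi=X_0\cos\varphi+X_1\sin\varphi,\qquad\text{so that}\qquad \|X^\varphi\|^2+\|X^{\varphi+\pi/2}\|^2=\|X\|^2 .
\]
Comparing the coefficients of $1,\xi,\xi^2$ in the hypothesis gives $P^\varphi Q^\varphi=\sum_kR_k^\varphi S_k^\varphi$ for every $\varphi$.

The continuous function $\|P^\varphi\|^2/\|P\|^2-\|Q^\varphi\|^2/\|Q\|^2$ is negated when $\varphi$ increases by $\pi/2$. Hence it vanishes at some $\varphi_0$, and also at $\varphi_1=\varphi_0+\pi/2$. This gives the equality in
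\[
\|P\|\|Q\|=\sum_{i=0}^1\|P^{\varphi_i}\|\|Q^{\varphi_i}\|
\le\sum_k\sum_{i=0}^1\|R_k^{\varphi_i}\|\|S_k^{\varphi_i}\|
\le\sum_k\|R_k\|\|S_k\| .
\]
The two inequalities are the induction hypothesis and Cauchy--Schwarz.
\end{proof}

Next we sum the Wick relations over contracted edges. We carry along a $0/1$-valued function $\chi$, which will later indicate a set of states of the Markov chain.

Let $F$ be a Wick function on $\{0,1\}^H$, let $J$ be a set of disjoint pairs $g=\{g',g''\}$, and let $H'$ be the set of unpaired variables. Given any order on $H'$, order $H$ by placing the pairs first, with $g''$ immediately after $g'$. Take polynomials $\psi(x)$ for this order. Introduce new variables $\xi_g$ for $g\in J$, and write $\xi^y=\prod_g\xi_g^{y_g}$. For $\chi:\{0,1\}^H\to\{0,1\}$ and $\sigma\in\{0,1\}^{H'}$, define
\[
P_\chi(\sigma)=\sum_{y\in\{0,1\}^J}\chi(\sigma y)\,\psi(\sigma y)\,\xi^y .
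\]
This polynomial is multi-affine, and $\|P_\chi(\sigma)\|^2=\sum_y\chi(\sigma y)F(\sigma y)$. We write $P(\sigma)$ when $\chi\equiv1$.

Fix $\alpha,\beta\in\{0,1\}^{H'}$. The set $\alpha y\oplus\beta z$ consists of $\alpha\oplus\beta$ and the pairs $g$ with $y_g\ne z_g$. In the relation~\eqref{eq:wick} for $\alpha y$ and $\beta z$, the sign $s_k$ of the $k$th term is therefore independent of $y$ and $z$. It is $+1$ for $k=g'$, it is $-1$ for $k=g''$, and it is $(-1)^{|\{l\in\alpha\oplus\beta\,:\,l<k\}|}$ for $k\in\alpha\oplus\beta$. For $k\in\alpha y\oplus\beta z$ put
\[
\tau(y,z,k)=s_k\,\psi(\alpha y\oplus k)\,\psi(\beta z\oplus k)\,\xi^y\xi^z .
\]
We claim that
\begin{equation}\label{eq:summed}
\sum_{k\in\alpha\oplus\beta}s_k\,P_\chi(\alpha\oplus k)\,P(\beta\oplus k)
=\sum_{y,z}\ \sum_{k\in\alpha y\oplus\beta z}\bigl(\chi(\alpha y\oplus k)-\chi(\alpha y)\bigr)\,\tau(y,z,k).
\end{equation}
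On the right, the terms with $\chi(\alpha y)$ sum to zero for each $y,z$, by~\eqref{eq:wick}. Among the terms with $\chi(\alpha y\oplus k)$, match the index $(y,z,g')$ with $(y\oplus g,z\oplus g,g'')$. Matched indices give the same strings $\alpha y\oplus k$ and $\beta z\oplus k$. They give the same monomial $\xi^y\xi^z$, because $y_g\ne z_g$. Their signs are opposite, so they cancel. The remaining terms have $k\in\alpha\oplus\beta$ and add up to the left side. This proves~\eqref{eq:summed}.

\begin{proof}[Proof of Theorem~\ref{thm:closure}]
The signs and the range of summation in~\eqref{eq:wick} depend only on $\alpha\oplus\beta$, so the relations survive negation and pinning. For contraction take $\chi\equiv1$. The right side of~\eqref{eq:summed} vanishes, so the polynomials $P(\sigma)$ satisfy~\eqref{eq:wick}, and $\|P(\sigma)\|^2=\sum_yF(\sigma y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wick}]
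Since $a,b,c,d$ are the sides of a possibly degenerate quadrilateral, there are complex numbers $\zeta_a,\zeta_b,\zeta_c$ of moduli $a,b,c$ with $\zeta_a+\zeta_b+\zeta_c=d$. Define a skew-symmetric $4\times4$ matrix by
\[
A_{12}=A_{34}=\sqrt{\zeta_a/d},\qquad A_{14}=A_{23}=\sqrt{\zeta_b/d},\qquad A_{13}=A_{24}=\sqrt{-\zeta_c/d}.
\]
Then $\Pf A=A_{12}A_{34}-A_{13}A_{24}+A_{14}A_{23}=1$, and $f(x)=d\,|\det A[x]|$ for every $x$.

Any function $\lambda|\det A[x]|$ with $\lambda>0$ and $A$ skew-symmetric is a Wick function: for each order, take the constant polynomials $\sqrt\lambda\,\Pf A[x]$. A product of such functions on disjoint variables has the same form, with a block-diagonal matrix. By Theorem~\ref{thm:closure}, $W$ is a Wick function.

To prove~\eqref{eq:exchange}, negate one half of every edge in $T$. For $i=1,\dots,4$, subdivide $e_i$ by a new vertex that has a third, dangling half-edge $i$. Give this vertex the indicator function of even parity. This function is $|\det A[x]|$ for the $3\times3$ skew-symmetric matrix with ones above the diagonal, so the total weight is still a Wick function. Contracting all edges leaves the Wick function $I\mapsto z_I^2$ on the four dangling half-edges. Now apply Lemma~\ref{lem:norm} to its relation~\eqref{eq:wick} with $\alpha=\emptyset$ and $\beta=\{1,2,3,4\}$.
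\end{proof}

For nonconstant $\chi$, the identity~\eqref{eq:summed} says the following. If $\chi$ rarely changes when one bit is flipped, then it has nearly the same distribution under two adjacent boundary conditions. To state this, put
\[
N_j(\sigma)=\Bigl(\sum_{y:\,\chi(\sigma y)=j}F(\sigma y)\Bigr)^{1/2},\qquad
\mathsf{D}(x)=\sum_{\substack{k\in H\\ \chi(x\oplus k)\ne\chi(x)}}F(x\oplus k),\qquad
\mathsf{M}(x)=\sum_{k\in H}F(x\oplus k).
\]

\begin{lemma}\label{lem:transport}
Let $i,j\in H'$ be distinct and $\sigma\in\{0,1\}^{H'}$. Put $\alpha=\sigma\oplus i$, $\beta=\sigma\oplus j$ and $\sigma'=\sigma\oplus i\oplus j$. Then
\[
\bigl|N_1(\sigma)N_0(\sigma')-N_0(\sigma)N_1(\sigma')\bigr|
\le\Bigl(\sum_y\mathsf{D}(\alpha y)\Bigr)^{1/2}\Bigl(\sum_z\mathsf{M}(\beta z)\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Here $\alpha\oplus\beta=\{i,j\}$. Up to sign, the left side of~\eqref{eq:summed} is
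\[
P_\chi(\sigma)P(\sigma')-P_\chi(\sigma')P(\sigma)=P_\chi(\sigma)P_{1-\chi}(\sigma')-P_\chi(\sigma')P_{1-\chi}(\sigma).
\]
Group the terms on the right side by $k$, and for $k\in\{g',g''\}$ also by the value of $y_g=1-z_g$. Within a group, $y$ and $z$ range independently. So each group is a product $RS$ of multi-affine polynomials,
\[
R=s_k\sum_y\bigl(\chi(\alpha y\oplus k)-\chi(\alpha y)\bigr)\psi(\alpha y\oplus k)\xi^y,\qquad
S=\sum_z\psi(\beta z\oplus k)\xi^z .
\]
Each pair $(y,k)$ and each pair $(z,k)$ occurs in at most one group. Summing over the groups therefore gives $\sum\|R\|^2\le\sum_y\mathsf{D}(\alpha y)$ and $\sum\|S\|^2\le\sum_z\mathsf{M}(\beta z)$.

Move either of the two products on the left to the right side, and apply Lemma~\ref{lem:norm}. The two resulting inequalities bound the absolute value in the statement by $\sum\|R\|\|S\|$. Cauchy--Schwarz completes the proof.
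\end{proof}

\section{FPRAS}\label{sec:fpras}

\begin{theorem}\label{thm:fpras}
The eight-vertex model has an FPRAS on 4-regular graphs for parameters in $\Ale\cap\Ble\cap\Cle$, and on 4-regular plane graphs for parameters in $\Ale\cap\Ble\cap\Fle$.
\end{theorem}

\begin{notation}
Let $F$ be a nonnegative function of the bits on the half-edges of $m\ge1$ edges. Write $\Omega_k$ for the set of assignments with exactly $k$ defects, $\Omega=\Omega_0\cup\Omega_2$, and $F(S)=\sum_{x\in S}F(x)$. When $F(\Omega_0)>0$, put $\rho(F)=F(\Omega)/F(\Omega_0)$.
\end{notation}

The Markov chain $\mathcal{MC}(F)$ runs on the assignments in $\Omega$ of positive weight. From $x$ it holds with probability $1/2$. Otherwise it flips a uniformly random pair of distinct half-edges to obtain $x'$, and if $x'\in\Omega$ it moves there with probability $\min\{1,F(x')/F(x)\}$. The chain is reversible, with stationary distribution proportional to $F$.

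The theorem rests on three lemmas, which we prove after deducing it. The second allows approximate weights, as Section~\ref{sec:quasi} will require.

\begin{lemma}\label{lem:conductance}
If $F$ is a Wick function with $F(\Omega_0)>0$, then $\mathcal{MC}(F)$ has conductance at least $1/(1056\,m^5\rho(F)^2)$.
\end{lemma}

\begin{lemma}\label{lem:count}
Let $F$ be a Wick function with $\rho(F)\le R$. Let $F/2\le\widetilde F\le2F$, and suppose the nonzero values of $\widetilde F$ lie in $[2^{-L},2^L]$. Given $R$, $L$, an oracle for $\widetilde F$, and an assignment in $\Omega_0$ of positive weight, one can estimate $\widetilde F(\Omega_0)$ within a factor $\exp(\pm\gamma)$, with probability at least $1-\delta$, in time polynomial in $m,R,L,1/\gamma$ and $\log(1/\delta)$.
\end{lemma}

\begin{lemma}\label{lem:ratio}
In both cases of Theorem~\ref{thm:fpras}, $Z(\emptyset)\ge1$ and $Z(T)\le Z(\emptyset)$ for all $T\subseteq E$.
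\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:fpras}]
First we make the weights positive. Replace $p=(a,b,c,d)$ by $(1-\eta)p+\eta(1,1,1,1)$, where $\eta=\eps/(3n4^n)$. Both regions are convex and contain $(1,1,1,1)$, so the new point lies in the same region. There are $4^n$ orientations, and the weight of each increases by at most $n\eta$. Since $Z(\emptyset)\ge1$, the partition function grows by a factor of at most $1+\eps/3$.

Now $W$ is a Wick function by Theorem~\ref{thm:wick}, and $\rho(W)\le1+\binom{2n}2$ by Lemma~\ref{lem:ratio}. Any Eulerian orientation has positive weight. Apply Lemma~\ref{lem:count} with $\widetilde F=F=W$, $L=O(n\log(1/\eta))$, $\gamma=\eps/3$ and $\delta=1/4$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:conductance}]
Write $Z=F(\Omega_0)$ and $\rho=\rho(F)$. Let $S\subseteq\Omega$. Exchanging $S$ with its complement if necessary, assume $F(\Omega_0\setminus S)\ge Z/2$. Let $\partial$ be the sum of $\min\{F(x),F(x')\}$ over all $x\in S$ and $x'\in\Omega\setminus S$ at Hamming distance two. The stationary flow out of $S$ is at least $\partial/(4m^2F(\Omega))$, so it suffices to show that
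\begin{equation}\label{eq:iso}
F(S)\le264\,m^3\rho^2\,\partial .
\end{equation}

Let $\chi$ be the indicator of $S$ on $\Omega$. If $x\in\Omega_1$, then all its neighbors $x\oplus k$ lie in $\Omega$, and we let $\chi(x)$ be the value of $\chi$ at a neighbor of largest weight. Elsewhere put $\chi=0$. For $x\in\Omega_1$, each term $F(x\oplus k)$ of $\mathsf{D}(x)$ equals the term of $\partial$ for the pair formed by $x\oplus k$ and the chosen neighbor. Two strings at distance two have two common neighbors, and each string has $2m$ neighbors. Hence
\begin{equation}\label{eq:DM}
\sum_{x\in\Omega_1}\mathsf{D}(x)\le2\partial,\qquad \sum_{x\in\Omega_1}\mathsf{M}(x)\le2m\rho Z .
\end{equation}
Put $\Delta=(4m\rho Z\partial)^{1/2}$.

\medskip\noindent\textbf{Assignments without defects.}
Order the edges. Regard $\sigma\in\{0,1\}^k$ as a defect-free assignment to the first $k$ edges, and define $N_j(\sigma)$ by contracting all later edges. Let $\sigma0$ and $\sigma1$ be its two extensions to the next edge. Then $N_j(\sigma)^2=N_j(\sigma0)^2+N_j(\sigma1)^2$. The identity $(u_0^2+u_1^2)(v_0^2+v_1^2)=(u_0v_0+u_1v_1)^2+(u_0v_1-u_1v_0)^2$ gives
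\[
N_1(\sigma)N_0(\sigma)\le N_1(\sigma0)N_0(\sigma0)+N_1(\sigma1)N_0(\sigma1)
+\bigl|N_1(\sigma0)N_0(\sigma1)-N_0(\sigma0)N_1(\sigma1)\bigr| .
\]
Bound the last term by Lemma~\ref{lem:transport}, taking $i$ and $j$ to be the halves of edge $k+1$. As $\sigma$ and $y$ vary, the strings $\alpha y$ are distinct elements of $\Omega_1$, and likewise for $\beta z$. By Cauchy--Schwarz and~\eqref{eq:DM}, the last term sums to at most $\Delta$ over $\sigma\in\{0,1\}^k$.

Thus $\sum_{\sigma\in\{0,1\}^k}N_1(\sigma)N_0(\sigma)$ drops by at most $\Delta$ when $k$ increases by one. At $k=m$ it is zero, because a complete assignment has only one value of $\chi$. So at $k=0$ it is at most $m\Delta$. Writing $U^2=F(S\cap\Omega_0)$ and using $F(\Omega_0\setminus S)\ge Z/2$, we get
\begin{equation}\label{eq:U}
U^2\le2m^2\Delta^2/Z .
\end{equation}

\noindent\textbf{Assignments with two defects.}
Choose two edges and an assignment $\sigma$ to their half-edges that makes both of them defects. There are at most $2m^2$ such choices, and they partition $\Omega_2$. Contract all other edges. One of the four defect-free assignments $\sigma'$ to the two edges has $N_0(\sigma')^2\ge Z/8$. It differs from $\sigma$ on exactly one half of each edge, so the strings $\alpha y$ and $\beta z$ in Lemma~\ref{lem:transport} again lie in $\Omega_1$. Since $N_1(\sigma')\le U$, that lemma gives $N_1(\sigma)N_0(\sigma')\le UN_0(\sigma)+\Delta$, and hence
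\[
N_1(\sigma)^2\le\frac{16}{Z}\bigl(U^2N_0(\sigma)^2+\Delta^2\bigr).
\]
Summing over all choices yields $F(S\cap\Omega_2)\le16\rho U^2+32m^2\Delta^2/Z$. With~\eqref{eq:U} and $\rho\ge1$, we conclude that $F(S)\le66\rho m^2\Delta^2/Z$. This is~\eqref{eq:iso}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Replacing $F$ by $\widetilde F$ changes the conductance and $\rho$ by a factor of at most $4$. Every state of $\mathcal{MC}(\widetilde F)$ has stationary probability at least $4^{-m-L}$. Let $\mu$ be the distribution on $\Omega_0$ proportional to $\widetilde F$. By Lemma~\ref{lem:conductance}, running the chain and rejecting states in $\Omega_2$ samples from $\mu$ in time polynomial in $m,R,L$ and the logarithm of the inverse error. We make this error negligible and treat the samples as exact.

We apply self-reduction~\cite{JVV} along a random assignment $x\sim\mu$. For $0\le k<m$, let $\widetilde F_k$ be obtained by pinning the first $k$ edges to their values in $x$. Let $\mu_k$ be the probability under $\mu$ that edge $k+1$ agrees with $x$, given that the first $k$ edges do. Then
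\[
\widetilde F(\Omega_0)=\widetilde F(x)\Big/\prod_{k<m}\mu_k .
\]
Each pinning occurs with probability $\widetilde F_k(\Omega_0)/\widetilde F(\Omega_0)$, and different pinnings describe disjoint subsets of $\Omega$. Hence $\mathbb{E}\,\rho(\widetilde F_k)\le\rho(\widetilde F)\le4R$. Also $\Pr[\mu_k<1/(40m)]\le1/(40m)$. By Markov's inequality and a union bound, with probability at least $0.95$ every $k$ satisfies
\[
\rho(\widetilde F_k)\le160mR\qquad\text{and}\qquad\mu_k\ge1/(40m).
\]
Each $\widetilde F_k$ is within a factor $2$ of a Wick function, by Theorem~\ref{thm:closure}. So on this event we can sample from each conditional distribution in polynomial time, starting the chain at $x$. By the Chernoff bound, polynomially many samples estimate all the $\mu_k$ within a factor $\exp(\pm\gamma/m)$ with probability at least $0.95$. Output the median of $O(\log(1/\delta))$ independent repetitions.
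\end{proof}

The ratio bound in Lemma~\ref{lem:ratio} appears in~\cite{CLLY} for two defects. We give a short proof based on the even-subgraph form of the model used in~\cite{CL1,CL2}.

\begin{proof}[Proof of Lemma~\ref{lem:ratio}]
Put $s=a+b+c+d$, $\hat a=b+c-a-d$, $\hat b=a+c-b-d$ and $\hat c=a+b-c-d$. With $t_i=(-1)^{x_i}$, the weights~\eqref{eq:f} satisfy
\[
8f=s(1+t_1t_2t_3t_4)-\hat a(t_1t_2+t_3t_4)-\hat b(t_1t_4+t_2t_3)-\hat c(t_1t_3+t_2t_4).
\]
Expand the product over the vertices, and sum over the two states of each edge. In these variables $t_{e''}=-t_{e'}$ for $e\notin T$, and $t_{e''}=t_{e'}$ for $e\in T$. A monomial survives only if it contains both halves of each edge or neither. Thus it corresponds to a set $Y\subseteq E$ with all degrees even, and the sum over edge states contributes $4^n(-1)^{|Y\setminus T|}$.

Let $n_a$, $n_b$, $n_c$ count the vertices of degree two in $Y$ whose monomials carry $\hat a$, $\hat b$, $\hat c$ respectively, and let $n_0$ count the other vertices. Summing degrees shows that $|Y|\equiv n_a+n_b+n_c\pmod2$. Therefore, for all parameters,
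\begin{equation}\label{eq:even}
Z(T)=2^{-n}\sum_Y(-1)^{|Y\cap T|}\,s^{n_0}\,\hat a^{n_a}\,\hat b^{n_b}\,\hat c^{n_c}.
\end{equation}

In $\Ale\cap\Ble\cap\Cle$ we have $\hat a,\hat b,\hat c\ge0$. In the planar case $\hat a,\hat b\ge0$, and $n_c$ is even. To see the latter, decompose $Y$ and $E\setminus Y$ into closed curves. A curve of the first family crosses a curve of the second exactly at the $n_c$ vertices, and two closed curves in the plane cross an even number of times.

So in both cases every term of $Z(\emptyset)$ is nonnegative, which gives $Z(T)\le Z(\emptyset)$. The term $Y=\emptyset$ is $(s/2)^n$, and $s\ge2\max(a,b,c,d)=2$ in $\Fle$.
\end{proof}

\section{The Entire Disordered Phase}\label{sec:quasi}

\begin{theorem}\label{thm:quasi}
Let $p=(a,b,c,d)\in\Fle$. Suppose its four entries are positive, or the four inequalities defining $\Fle$ are strict. Then $Z(G;p)$ has a randomized approximation scheme with running time $(n/\eps)^{O(\log n)}$.
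\end{theorem}

Fix a constant $\theta\in(0,1]$. For $q\in\Fle\cap[\theta,1]^4$, a \emph{$q$-network} is a connected network whose vertex functions are obtained by negation and pinning from the function~\eqref{eq:f} with weights $q$.

Each vertex function of a $q$-network is zero on strings of one parity and lies in $[\theta,1]$ on the others. The assignments of positive weight with defect set $T$ are therefore the solutions of a linear system over $\mathbb{F}_2$. By connectivity, its solvability depends only on the parity of $|T|$, and a solvable system has $2^{|E|-|V|+1}$ solutions. In particular we can test whether $Z(T)=0$, and otherwise find an assignment of positive weight. If two edges $g,w$ share a vertex, flipping their half-edges at that vertex shows that
\begin{equation}\label{eq:lip}
Z(T\oplus g\oplus w)\le Z(T)/\theta .
\end{equation}

The next lemma supplies the cut. The same cut must work for every edge $e$, since this is what lets the algorithm renew its estimates.

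\begin{lemma}\label{lem:cut}
Consider a $q$-network with $\nu\ge2$ vertices, $m$ edges and $Z(\emptyset)>0$, and fix an edge $r$. Suppose we know $Z(r\oplus e)$ within a factor $4$ for every edge $e$. Then in polynomial time we can partition the vertices into connected \emph{blocks} of size at most $\nu/2$, so that the set $C$ of edges between distinct blocks satisfies
\[
Z(r\oplus e\oplus u\oplus g)\le2^{10}\theta^{-5}m^2\,Z(r\oplus e)\qquad\text{for all }e\in E\text{ and }u,g\in C .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:quasi}]
Suppose first that the four inequalities are strict. Then $p^*=\frac s2(1,1,1,1)-p$, where $s=a+b+c+d$, is positive and lies in $\Fle$. Passing from $p$ to $p^*$ preserves $s$ and negates $\hat a,\hat b,\hat c$. This multiplies the term of $Y$ in~\eqref{eq:even} by $(-1)^{|Y|}$, so $Z(\emptyset)$ for $p$ equals $Z(E)$ for $p^*$. After rescaling and negating half-edges, it therefore suffices in both cases to approximate the partition function of a disjoint union of $p$-networks with $p$ positive.

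Let $\theta$ be the least entry of $p$. Put $K=\lceil2n/\theta\rceil$, $\gamma=\eps/(4n)$, and
\[
q_i=(1-i/K)(1,1,1,1)+(i/K)\,p\ \in\ \Fle\cap[\theta,1]^4\qquad(0\le i\le K).
\]
For a fixed graph with at most $n$ vertices and fixed negations and pins, write $Z_i(T)$ for $Z(T)$ under the weights $q_i$. Since $(1-\frac1{2n})q_{i-1}\le q_i\le q_{i-1}$ coordinatewise,
\begin{equation}\label{eq:step}
Z_{i-1}(T)/2\le Z_i(T)\le Z_{i-1}(T).
\end{equation}
We describe a recursive procedure that takes a $q_j$-network with $\nu\le n$ vertices. With probability at least $3/4$ it returns $Z_j(\emptyset)$ within a factor $\exp(\pm(2\nu-1)\gamma)$. Note that $\exp(2n\gamma)<2$.

\medskip\noindent\textbf{The procedure.}
If $\nu=1$ or $Z_j(\emptyset)=0$, answer exactly. Otherwise fix an edge $r$. For $i=0,1,\dots,j$ in turn, we estimate all the values $Z_i(r\oplus e)$ to the stated accuracy. The estimate for $i=j$ and $e=r$ is the output. For $i=0$ every value is $2^{m-\nu+1}$.

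Let $i\ge1$. By~\eqref{eq:step}, the estimates from stage $i-1$ are within a factor $4$ of $Z_i(r\oplus e)$. Lemma~\ref{lem:cut} provides blocks and a cut $C$. For each edge $e$, negate one half of each edge in the set $r\oplus e$, and contract $E\setminus C$. By Theorems~\ref{thm:closure} and~\ref{thm:wick}, the result is a Wick function $F$ on the half-edges of $C$. It satisfies
\[
F(\Omega_0)=Z_i(r\oplus e),\qquad F(\Omega_2)=\sum_{\{u,g\}\subseteq C,\ u\ne g}Z_i(r\oplus e\oplus u\oplus g).
\]
Hence $\rho(F)=O(n^4)$. The nonzero values of $F$ lie between $\theta^n$ and $4^n$, and the linear system gives a starting state.

Each value $F(\sigma)$ is a product over the blocks $B$. The factor for $B$ is the partition function of the $q_i$-network on $B$ whose cut half-edges are pinned according to $\sigma$. Define $\widetilde F(\sigma)$ by estimating these factors recursively, and store every answer so that $\widetilde F$ is a fixed function. There are at least two blocks, so the error in $\log\widetilde F(\sigma)$ is at most $\sum_B(2|B|-1)\gamma\le(2\nu-2)\gamma$. Lemma~\ref{lem:count} estimates $\widetilde F(\Omega_0)$ with a further error of $\gamma/2$. Rounding to $O(\log(n/\eps))$ significant bits adds at most another $\gamma/2$. The total error is at most $(2\nu-1)\gamma$, as required.

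\medskip\noindent\textbf{Success probability and time.}
Use Lemma~\ref{lem:count} with $\delta=1/(10Km)$, and stop each use at its prescribed time bound. One run of the procedure then requests at most $M=\operatorname{poly}(n/\eps)$ block estimates. Answer each new request by the median of $O(\log M)$ independent recursive runs, so that it is inaccurate with probability at most $1/(10M)$.

For the analysis, draw the answers to all possible requests in advance, and replace each inaccurate answer by the exact value. With these oracles, all of the at most $Km$ uses of Lemma~\ref{lem:count} succeed with probability at least $0.9$. The actual run differs only if it receives an inaccurate answer. Each new answer is independent of the past, so this has probability at most $0.1$. The procedure therefore succeeds with probability at least $3/4$.

One run does $\operatorname{poly}(n/\eps)$ work and makes $\operatorname{poly}(n/\eps)$ recursive calls on networks of at most half the size. The total time is $(n/\eps)^{O(\log n)}$. Finally, multiply the estimates for the components of $G$, each amplified by taking a median. The result is correct within a factor $\exp(\pm\eps/2)$.
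\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
Write $h(e)=Z(r\oplus e)^{1/2}$ and $h(e,u,g)=Z(r\oplus e\oplus u\oplus g)^{1/2}$. All these numbers are positive. For each vertex $v$, let $\ell(v)$ be our estimate of $h$ at some edge incident to $v$; it is correct within a factor $2$. Put $\kappa=2\theta^{-1/2}$. By~\eqref{eq:lip},
\begin{equation}\label{eq:level}
\ell(v)/\kappa\le h(g)\le\kappa\,\ell(v)\qquad\text{for every edge $g$ at $v$.}
\end{equation}

Insert the vertices in nonincreasing order of $\ell$. Stop as soon as the subgraph they induce has a component $X$ with more than $\nu/2$ vertices. Let $v^*\in X$ be the last vertex inserted, and put $t=\ell(v^*)$. The blocks are $\{v^*\}$, the components of $X\setminus\{v^*\}$, and the components of $V\setminus X$. Each has at most $\nu/2$ vertices.

An edge of $C$ either is incident to $v^*$ or joins $X$ to a vertex not yet inserted. So it has an endpoint in $X$ and an endpoint with $\ell\le t$. By~\eqref{eq:level}, every edge of $C$ has $h\le\kappa t$, and every edge with an endpoint in $X$ has $h\ge t/\kappa$.

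Fix $e\in E$ and $u\in C$. Let $g$ and $w$ be edges that share a vertex. Apply~\eqref{eq:exchange} with $T=\{r\}$ to the edges $e,u,g,w$, and then use~\eqref{eq:lip}:
\begin{align*}
h(e,u,g)\,h(w)&\le h(e,u,w)\,h(g)+h(e,g,w)\,h(u)+h(u,g,w)\,h(e)\\
&\le h(e,u,w)\,h(g)+2\theta^{-1/2}h(e)\,h(u).
\end{align*}
Put $\Gamma(g)=h(e,u,g)/\bigl(h(e)h(u)h(g)\bigr)$. Dividing by $h(e)h(u)h(g)h(w)$, and noting that $h(e,u,u)=h(e)$, we obtain
\[
\Gamma(g)\le\Gamma(w)+\frac{2\theta^{-1/2}}{h(g)h(w)},\qquad \Gamma(u)=\frac1{h(u)^2}.
\]
Now let $g\in C$. Since $X$ is connected, there is a sequence of at most $m$ edges from $g$ to $u$ in which consecutive edges share a vertex and every edge has an endpoint in $X$. Summing along this sequence gives $\Gamma(g)\le2m\theta^{-1/2}\kappa^2/t^2$. Therefore
\[
\frac{h(e,u,g)}{h(e)}=\Gamma(g)\,h(u)\,h(g)\le2m\theta^{-1/2}\kappa^4 .
\]
Squaring proves the lemma.
\end{proof}

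\end{document}
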